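\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}

\newcommand{\ALG}{\mathsf{ALG}}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbR}{\mathbb R}
\newcommand{\sE}{\mathsf E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\vac}{\mathrm{vac}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Tight Quantum Query Hardness for Optimizing Mean Field Spin Glasses}
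\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a quantum algorithm making $N^c$ superposition queries to a mixed $p$-spin Hamiltonian, Ising or spherical, cannot exceed the threshold $\ALG$ of classical message passing. In particular, the QAOA cannot do so at a depth growing as a small power of $N$, even with angles tuned to the instance. The proof reduces an arbitrary query algorithm to one site coupled to a bosonic field, and then follows a hypothetical well backward through the queries.
\end{abstract}

\maketitle

\section{Introduction}

Fix a non-zero polynomial $\xi(t)=\sum_{p=2}^{P}c_p^2t^p$, and let $G^{(p)}\in(\bbR^N)^{\otimes p}$ be independent tensors of IID standard Gaussians. The mixed $p$-spin Hamiltonian is
\[
H_N(\sigma)=\sum_{p=2}^P c_pN^{-\frac{p-1}{2}}\la G^{(p)},\sigma^{\otimes p}\ra,
\qquad\text{so that}\qquad
\bbE[H_N(\sigma)H_N(\sigma')]=N\xi\big(\la\sigma,\sigma'\ra/N\big).
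\]
The task is to maximize $H_N$ over a domain $\cX_N$, which is either the sphere of radius $\sqrt N$ or the cube $\{\pm1\}^N$.

Efficient classical algorithms are believed to stop at an explicit energy $\ALG$, which is often strictly below the maximum. On the sphere and the cube respectively,
\begin{equation}\label{eq:ALG}
\ALG=\int_0^1\sqrt{\xi''(t)}\,dt,
\qquad\qquad
\ALG=\inf_{\gamma\ge0}\Big\{\Phi_\gamma(0,0)-\frac12\int_0^1t\xi''(t)\gamma(t)\,dt\Big\}.
\end{equation}
Here $\Phi_\gamma$ solves the Parisi equation $\Phi_t+\frac12\xi''(\Phi_{xx}+\gamma\Phi_x^2)=0$ with $\Phi(1,x)=|x|$, and $\gamma$ need not be monotone. We take $\gamma$ smooth on $[0,1]$. This gives the same infimum as in \cite{AMS}, since the functional is continuous in $L^1(\xi''dt)$. For the pure spherical model, $\ALG=2\sqrt{(p-1)/p}$.

Hessian ascent and incremental message passing reach $\ALG-\eps$ \cite{Subag,Montanari,AMS}; on the cube, \cite{AMS} assumes that the infimum is attained. Conversely, Huang and Sellke \cite{HS1,HS2} proved that Lipschitz algorithms do no better on the sphere, nor on the cube when $\xi$ is even. Sellke \cite{Sellke} extended this to constant degree polynomials for pure spherical models.

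Whether quantum algorithms face the same threshold has been much less clear. The main candidate is the quantum approximate optimization algorithm (QAOA) \cite{FGG}. On dense pure Ising models with even $p\ge4$, it is known to be suboptimal at constant depth \cite{BGMZ} and at depth $o(\log\log N)$ \cite{AM}. On sparse instances, overlap gap arguments apply up to a small multiple of $\log N$ \cite{FGG2,CLSS,CHM}; see also \cite{Anschuetz}. These proofs rest on locality or stability estimates which deteriorate at least exponentially with the depth. Crossing the barrier at larger depth has therefore remained a possible route to quantum advantage \cite{GM}. Stability barriers can indeed be overcome by quantum algorithms in related problems, such as sampling in a shattered phase \cite{ZSSJ}.

We prove that the classical threshold persists for a polynomial number of quantum queries, with no restriction on the computation between them.

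\subsection{Statement of Results}

\begin{definition}\label{def:alg}
A \textbf{quantum query algorithm} acts on a finite-dimensional Hilbert space with an orthonormal basis $\{|a\ra\}$. It consists of unitaries $U_0,\dots,U_T$, real numbers $\theta_1,\dots,\theta_T$, query points $\sigma_1(a),\dots,\sigma_T(a)$ in the convex hull of $\cX_N$, and outputs $\sigma_{T+1}(a)\in\cX_N$. None of these depend on $H_N$. With
\[
O_t|a\ra=e^{i\theta_tH_N(\sigma_t(a))}|a\ra,
\]
the algorithm measures $U_TO_T\cdots U_1O_1U_0|0\ra$ in the given basis and returns $\sigma^{\rm out}=\sigma_{T+1}(a)$. Its \textbf{cost} is $T+\sum_t|\theta_t|$.
\end{definition}

The memory and the unitaries are arbitrary, so randomness and intermediate measurements are allowed. Controlled queries are allowed because $H_N(0)=0$. A directional derivative of $H_N$ is a linear combination of $P+1$ values, so gradients can be estimated as in \cite{Jordan}.

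\begin{theorem}\label{thm:main}
There is $c=c(\xi)\in(0,1)$ such that the following holds on both the sphere and the cube. For every $\eps>0$ and $N\ge N_0(\xi,\eps)$, every quantum query algorithm of cost at most $N^c$ satisfies
\[
\bbP\big[H_N(\sigma^{\rm out})/N\ge\ALG+\eps\big]\le e^{-N^c}.
\]
\end{theorem}

The depth $T$ QAOA starts from the uniform superposition on $\{\pm1\}^N$. For $t=1,\dots,T$ it applies $e^{-i\gamma_tH_N}$ and then $e^{-i\beta_t\sum_k\mathsf X_k}$, where $\mathsf X_k$ flips spin $k$. The probability in Theorem~\ref{thm:main} is small enough to let the angles depend on the instance.

\begin{corollary}\label{cor:QAOA}
Fix $\eps>0$ and let $T\le N^{c/3}$. Let $\sigma^{\beta,\gamma}$ be the output of the depth $T$ QAOA. Then, with the supremum taken over $\beta\in\bbR^T$ and $\gamma\in[-N^{c/3},N^{c/3}]^T$,
\[
\lim_{N\to\infty}\bbE\Big[\sup_{\beta,\gamma}\ \bbP\big[H_N(\sigma^{\beta,\gamma})/N\ge\ALG+\eps\ \big|\ H_N\big]\Big]=0.
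\]
\end{corollary}

\subsection{Discussion}

Theorem~\ref{thm:main} also applies to arbitrary instance-independent mixers and initial states, to digitized quantum annealing, and to classical warm starts, provided the total cost is at most $N^c$. It allows odd interactions on the cube. We make no attempt to compute $c$. We do not treat external fields or continuous-time evolution, and the theorem says nothing about algorithms that read the entire disorder. Quantum lower bounds with real-valued queries were recently obtained for convex optimization in \cite{Augustino,Childs}, by different methods.

\subsubsection*{Discussion of Proof Technique}

A query algorithm need not be stable, and we do not use an overlap gap property. We take from \cite{Sellke} the plan of turning a point above $\ALG$ into a \emph{well} and then following that well. There the well is followed as the disorder varies. Here it is followed backward through the algorithm's own queries. To obtain wells in mixed and Ising models, we add a potential modeled on the generalized TAP correction of \cite{CPS}.

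The argument takes place in a model of one site coupled to a bosonic field. For the QAOA at fixed depth, such a model was derived by a cavity calculation in \cite{Boulebnane}, building on the formulas of \cite{BGMZ}. That derivation is an induction over layers and uses the product structure of the mixer. We instead view query algorithms as completely bounded forms, following \cite{ABP}, and apply the cavity method to an \emph{extremal} form.

\subsection{From Query Algorithms to Wells}\label{subsec:reduction}

We argue by contradiction along a sequence $N\to\infty$. A quantity is \textbf{tame} if its size is at most $N^{o(1)}$, and \textbf{negligible} if its size is at most $N^{-a}$ for some fixed $a>0$ and all large $N$. We write $u\approx v$ if $u-v$ is negligible. \emph{Outside the proof of Corollary~\ref{cor:QAOA}, $O(\cdot)$ hides tame factors.} All such bounds are uniform in the indices that appear.

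Inner products are antilinear in the first argument, and we write
\[
g(u,v)=\Re\la u,v\ra,\qquad\omega(u,v)=\Im\la u,v\ra.
\]
Let $\mathcal F$ be the bosonic Fock space over $\ell^2$, with vacuum $\vac$. For $\kappa\in\ell^2$, let $Z(\kappa)$ be the self-adjoint sum of the corresponding creation and annihilation operators. Then $Z(\kappa)\vac=\kappa$, and
\begin{equation}\label{eq:weyl}
e^{iZ(\kappa)}e^{iZ(\kappa')}=e^{-i\omega(\kappa,\kappa')}e^{iZ(\kappa+\kappa')},
\qquad
\la\vac,e^{iZ(\kappa)}\vac\ra=e^{-|\kappa|^2/2}.
\end{equation}
In particular $e^{-iZ(\kappa')}Z(\kappa)e^{iZ(\kappa')}=Z(\kappa)-2\omega(\kappa,\kappa')$.

\begin{definition}\label{def:model}
Let $T$ and $\theta_1,\dots,\theta_T\in\bbR$ be tame. Let $\hat y_1,\dots,\hat y_{T+1}$ be self-adjoint operators with finite spectra and tame norms on a separable Hilbert space $\cH_0$. Let $a\in\cH_0$ be a unit vector and $k_1,\dots,k_T\in\ell^2$. On $\cH=\cH_0\otimes\mathcal F$, set $\Omega=a\otimes\vac$, $V_0=1$, and
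\[
V_t=e^{i\theta_t\hat y_t\otimes Z(k_t)}V_{t-1},\qquad
y_t=V_{t-1}^*\hat y_tV_{t-1},\qquad
Y_t=y_t\Omega,\qquad
Z_t(\kappa)=V_t^*Z(\kappa)V_t.
\]
These data form a \textbf{single-site model} if $\la k_s,k_t\ra\approx\xi'(\la Y_s,Y_t\ra)$ for $s,t\le T$, and the output $x=y_{T+1}$ satisfies $|x\Omega|\approx1$. For the cube we also require $x^2=1$. The \textbf{energy} of the model is $\cY(x\Omega)$, where
\[
\cY(v)=-2\sum_{t=1}^T\theta_t\Im\xi(\la v,Y_t\ra).
\]
\end{definition}

We write $\sE[\,\cdot\,]=\la\Omega,\cdot\,\Omega\ra$. In a single-site model there is a complex polynomial map $\varphi:\cH\to\ell^2$ with
\begin{equation}\label{eq:feature}
\la\varphi(u),\varphi(v)\ra=\xi'(\la u,v\ra),\qquad\varphi(Y_t)\approx k_t.
\end{equation}
Indeed, the map $u\mapsto\bigoplus_p\sqrt p\,c_pu^{\otimes(p-1)}$ has the first property. Any finite tuple of vectors is isometric to the columns of the square root of its Gram matrix, and $\|\sqrt G-\sqrt{G'}\|\le\|G-G'\|^{1/2}$. So composing with a suitable unitary onto $\ell^2$ gives the second property.

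\begin{definition}\label{def:well}
Let $X\in\cH$ with $q=|X|^2\le1$, and put $h=Z_T(\varphi(X))$. We call $X$ a \textbf{well} if there is an odd increasing $C^2$ function $\psi:\bbR\to\bbR$ with
\[
X\approx\psi(h)\Omega,\qquad\qquad\mathrm{gap}:=1-\xi''(q)\,\sE[\psi'(h)^2]>0,
\]
such that $1/q$, $1/\mathrm{gap}$, $\|\psi'\|_\infty$, $\|1/\psi'\|_\infty$ and $\|\psi''\|_\infty$ are tame.
\end{definition}

Thus a well is a non-zero, strictly stable solution of a TAP equation, with cavity field $h$. Theorem~\ref{thm:main} follows from the next three statements. In them $\eps\le1$, and $A(\xi,\eps)\ge1/\eps$ is the constant from Lemma~\ref{lem:potential}. We allow $\eps$ to vary along the sequence, but assume that $A(\xi,\eps)$ is tame.

\begin{proposition}\label{prop:cavity}
Suppose algorithms of tame cost reach energy $\ALG+\eps$ with probability at least $\exp(-N^{o(1)})$. Then there is a single-site model with energy at least $\ALG+\eps/3$.
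\end{proposition}

\begin{proposition}\label{prop:find-well}
A single-site model with energy at least $\ALG+\eps/3$ has a well.
\end{proposition}

\begin{theorem}\label{thm:no-well}
A single-site model has no well.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose the claim fails on one of the two domains for every $c=1/j$, with some $\eps_j\le1$. For each $j$ it fails at arbitrarily large $N$. Choose such an $N_j\ge j$ with $A(\xi,\eps_j)\le N_j^{1/j}$. Along this sequence, Propositions~\ref{prop:cavity} and~\ref{prop:find-well} produce a well. This contradicts Theorem~\ref{thm:no-well}.
\end{proof}

\subsection{Overview of the Backward Argument}

Suppose first that all relations in Definitions~\ref{def:model} and~\ref{def:well} were exact. The field $h$ commutes with the last query $y_T$, so $\psi(h)$ does too. Hence $\la X,Y_T\ra$ is real. A query shifts the field only through the imaginary part of this overlap, so the last query did not change $h$. Continuing backward, we find that $h$ is the initial Gaussian field. The Gaussian Poincar\'e inequality then contradicts $\mathrm{gap}>0$.

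With approximate relations, each backward step could multiply the error by a constant, which would limit us to $T$ of order $\log N$. Section~\ref{sec:no-well} shows that the total amplification is only polynomial. We bound it after a small non-real shift of the curvature of the well, and remove the shift by subharmonicity.

\section{Technical Preliminaries}

\subsection{Identities for Single-Site Models}

The operator $y_t$ commutes with every $Z_{t-1}(\kappa)$ and, for $t\le T$, with every $Z_t(\kappa)$. Commutation of self-adjoint operators always refers to their spectral projections. By \eqref{eq:weyl},
\begin{equation}\label{eq:shift}
Z_t(\kappa)=Z_{t-1}(\kappa)-2\theta_t\,\omega(\kappa,k_t)\,y_t.
\end{equation}
Therefore
\[
B_t\kappa:=Z_t(\kappa)\Omega=a\otimes\kappa-2\sum_{r\le t}\theta_r\omega(\kappa,k_r)Y_r
\]
defines a real-linear map of tame norm. Since $\omega(i\kappa,k)=-g(\kappa,k)$ and $\omega(v,iv')=g(v,v')$, we have
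\begin{equation}\label{eq:star}
g(v,B_t\kappa)-\omega(v,B_t(i\kappa))=-2\sum_{r\le t}\theta_r\Im\big(\la\kappa,k_r\ra\la v,Y_r\ra\big).
\end{equation}
Differentiating \eqref{eq:feature} gives
\begin{equation}\label{eq:dphi}
\la\varphi'(X)u,\varphi(Y)\ra=\xi''(\la X,Y\ra)\la u,Y\ra,
\qquad
\la\varphi'(X)u,\varphi'(X)u'\ra=\xi''(|X|^2)\la u,u'\ra\quad\text{if }u,u'\perp X.
\end{equation}

\subsection{Contractive Forms}

Let $\mathcal D_1,\dots,\mathcal D_n$ be sets. An \textbf{amplitude} is a function on their product of the form
\[
f(s_1,\dots,s_n)=\la b,f_n(s_n)\cdots f_1(s_1)a\ra,
\]
where $a,b$ are unit vectors and the $f_j(s_j)$ are contractions on a Hilbert space. A finitely supported function $w$ is a \textbf{contractive form} if $|\sum_sw(s)f(s)|\le1$ for all amplitudes $f$.

Taking tensor products shows that a product of amplitudes is an amplitude. Hence contractive forms are closed under multiplication by amplitudes. They are also closed under convex combinations, and under pushforward by maps acting on each argument separately.

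\begin{proposition}[\cite{CS}; see also {\cite[Section 2]{ABP}}]\label{prop:CS}
Let $w$ be a contractive form on a product of finite sets $\mathcal D_j\subset\bbR$. Then there are unit vectors $a,b$ in a separable Hilbert space, and self-adjoint operators $\hat y_j$ with spectrum in $\mathcal D_j$, such that for all scalar functions $f_j$,
\[
\sum_sw(s)\prod_jf_j(s_j)=\la b,f_n(\hat y_n)\cdots f_1(\hat y_1)a\ra.
\]
\end{proposition}

The Christensen--Sinclair theorem is usually stated with fixed contractions between consecutive factors. To remove them, dilate each to a unitary using its own new direct summand, extend each $\hat y_j$ by a scalar from $\mathcal D_j$, and conjugate.

\subsection{A Potential Adapted to the Threshold}

The formulas \eqref{eq:ALG} enter only through the next lemma, which is proved in Section~\ref{sec:deferred}.

\begin{lemma}\label{lem:potential}
For $\eps\in(0,1]$ there are $A=A(\xi,\eps)\ge1/\eps$ and a smooth function $\Lambda(q,m)$ on $[0,1]\times\bbR$, even in $m$, with the following properties.
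\begin{enumerate}
\item[(a)] The function $u=-1/\Lambda_{mm}$ takes values in $[1/A,A]$. Also $|\Lambda_{mmm}|\le A$ and $|\Lambda_{qm}|\le A(1+|m|)$, while $|\Lambda|,|\Lambda_q|,|\Lambda_{qq}|\le A(1+m^2)$.
\item[(b)] Every random variable $m$ with $\bbE m^2=q\le1$ satisfies
\[
-2\,\bbE\Lambda_q(q,m)\ge\xi''(q)\,\bbE u(q,m)+1/A.
\]
\item[(c)] We have $\Lambda(0,0)-\bbE\Lambda(1,m)\le\ALG+\eps/4$ whenever $\bbE m^2=1$ (for the sphere) or $m^2=1$ (for the cube).
\end{enumerate}
\end{lemma}

\section{Proof of Proposition~\ref{prop:cavity} via the Cavity Method}

We first bound the coordinates of the queries. On the cube the next lemma holds with $M=1$; the spherical case is deferred to Section~\ref{sec:deferred}.

\begin{lemma}\label{lem:deloc}
We may assume that all query points and outputs lie in $[-M,M]^N$ for a tame $M\ge1$.
\end{lemma}

\subsection{An Extremal Form}

Set $n=2T+1$ and $o=T+1$. Extend the strengths by $\theta_o=0$ and $\theta_{n+1-t}=-\theta_t$ for $t\le T$. We consider contractive forms in $\sigma=(\sigma_1,\dots,\sigma_n)$, where every $\sigma_j$ lies in $[-M,M]^N$ and also $\sigma_o\in\cX_N$. Write $R_{jl}=\la\sigma_j,\sigma_l\ra/N$. Each $R_{jl}/M^2$ is an average of $N$ amplitudes, so multiplying by it preserves contractivity.

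For complex $\lambda=(\lambda_{jl})_{j\ge l}$ and real $\tau\in[0,N^{1/3}]$, define
\begin{align}
\Psi(\sigma)
&=\bbE\exp\Big(i\sum_j\theta_jH_N(\sigma_j)+\frac\tau NH_N(\sigma_o)+\sum_{j\ge l}\lambda_{jl}R_{jl}\Big)\notag\\
&=\exp\Big(-\frac N2\sum_{j,l}\theta_j\theta_l\xi(R_{jl})+i\tau\sum_l\theta_l\xi(R_{ol})+\frac{\tau^2\xi(1)}{2N}+\sum_{j\ge l}\lambda_{jl}R_{jl}\Big).\label{eq:Psi}
\end{align}
For a contractive form $w$, put $\cZ(w,\lambda,\tau)=\sum_\sigma w(\sigma)\Psi(\sigma)$ and
\[
\mathcal O(w,\lambda,\tau)=\log|\cZ(w,\lambda,\tau)|-N^{-1/4}|\lambda|^2-\tau(\ALG+\eps/2).
\]
Gaussian concentration gives $\bbE\exp(\tau\max_{\cX_N}H_N/N)\le e^{C\tau}$ with $C=C(\xi)$. Expanding the $\lambda$ factor in a power series and applying contractivity for fixed $H_N$, we obtain
\begin{equation}\label{eq:Zbound}
\log|\cZ(w,\lambda,\tau)|\le C\tau+M^2n|\lambda|.
\end{equation}
So $\mathcal O$ is bounded above, and $\mathcal O\le N^{1/4+o(1)}$ when $\tau=0$.

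The algorithm supplies a larger value. Let $\Pi_t(v)$ project onto the basis states with $\sigma_t(a)=v$, and set
\[
w_{\rm alg}(\sigma)=\la0|U_0^*\Pi_1(\sigma_n)U_1^*\cdots\Pi_T(\sigma_{o+1})U_T^*\,\Pi_{T+1}(\sigma_o)\,U_T\Pi_T(\sigma_T)\cdots U_1\Pi_1(\sigma_1)U_0|0\ra.
\]
This form is contractive, because $\sum_v\Pi_t(v)\otimes f(v)$ is a contraction whenever each $f(v)$ is. Moreover $\cZ(w_{\rm alg},0,\tau)=\bbE\exp(\tau H_N(\sigma^{\rm out})/N)$. Hence
\[
\mathcal O(w_{\rm alg},0,N^{1/3})\ge\eps N^{1/3}/2-N^{o(1)}=N^{1/3-o(1)}.
\]

Now fix $(w,\lambda,\tau)$ whose objective is within $1/N$ of $\sup\mathcal O$, with $(\lambda,\tau)$ exactly optimal for this $w$. The preceding bounds show that $\tau>0$ and $|\lambda|\le N^{1/3}$. For any form $w'$, write
\[
\la f\ra_{w'}=\frac{\sum_\sigma w'(\sigma)\Psi(\sigma)f(\sigma)}{\cZ(w,\lambda,\tau)},
\]
where the denominator always uses $w$. Finally set $Q_{jl}=Q_{lj}=2N^{-1/4}\overline{\lambda_{jl}}$. Extremality forces the overlaps to concentrate at $Q$, under every contractive form at once.

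\begin{lemma}\label{lem:pin}
Each $Q_{jl}$ is tame. For each fixed polynomial $f$, uniformly over contractive $w'$,
\[
|\la1\ra_{w'}|\le e^{1/N},\qquad\qquad\la f(R_{jl})-f(Q_{jl})\ra_{w'}\approx0.
\]
\end{lemma}

\begin{proof}
Replacing $w$ by $w'$ and $\lambda_{jl}$ by $\lambda_{jl}+z$ increases $\mathcal O$ by at most $1/N$. This says that
\[
\big|\la e^{z(R_{jl}-Q_{jl})}\ra_{w'}\big|\le\exp\big(1/N+N^{-1/4}|z|^2\big),\qquad z\in\mathbb C.
\]
Taking $z=0$ gives the first bound. Cauchy's estimate on $|z|=N^{1/8}$ gives $|\la(R_{jl}-Q_{jl})^d\ra_{w'}|\le e^2d!\,N^{-d/8}$. Since $\la1\ra_w=1$ and $|\la R_{jl}\ra_w|\le eM^2$, the number $Q_{jl}$ is tame. Now expand $f$ around $Q_{jl}$.
\end{proof}

As $\tau>0$, optimality gives $\partial_\tau\mathcal O\ge0$. By \eqref{eq:Psi} and Lemma~\ref{lem:pin}, the sum $-\sum_l\theta_l\Im\xi(Q_{ol})$ is then at least $\ALG+\eps/2$, up to a negligible error. Reversing the $n$ indices and conjugating $w$ and $\lambda$ preserves contractivity and $\mathcal O$. It exchanges the contributions of $l<o$ and $l>o$ to this sum. We may therefore assume
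\begin{equation}\label{eq:energyQ}
-2\sum_{t=1}^T\theta_t\Im\xi(Q_{ot})\ge\ALG+2\eps/5.
\end{equation}

\subsection{Removing One Coordinate}

For $k\le N$ and $s\in[0,1]$, let $\sigma^{k,s}$ be obtained from $\sigma$ by multiplying the coordinate $\sigma_{jk}$ by $\sqrt s$ for every $j\ne o$. For a function $f$ of $\mathsf y=(\mathsf y_1,\dots,\mathsf y_n)\in[-M,M]^n$, define
\[
\mathcal G_s[f]=\frac1N\sum_{k=1}^N\frac{\sum_\sigma w(\sigma)\Psi(\sigma^{k,s})f(\sigma_{1k},\dots,\sigma_{nk})}{\cZ(w,\lambda,\tau)}.
\]
If $f$ is an amplitude, the pushforward of $w(\sigma)f(\sigma_{1k},\dots,\sigma_{nk})$ under $\sigma\mapsto\sigma^{k,s}$ is contractive. So by Lemma~\ref{lem:pin}, $e^{-1/N}\mathcal G_s$ is a contractive form.

Apply Proposition~\ref{prop:CS} at $s=1$. Since $\mathcal G_1[1]=1$, the two unit vectors satisfy $a\approx b$. Hence for $j\ge l$,
\[
Q_{jl}\approx\la R_{jl}\ra_w=\mathcal G_1[\mathsf y_j\mathsf y_l]\approx\la\hat y_ja,\hat y_la\ra.
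\]
Applying $\xi'$ entrywise preserves positive semidefiniteness. Thus there are $k_1,\dots,k_n\in\ell^2$ with
\begin{equation}\label{eq:k}
K_{jl}=K_{lj}:=\la k_j,k_l\ra\approx\xi'(Q_{jl}),\qquad j\ge l.
\end{equation}
By \eqref{eq:weyl}, the following function is an amplitude:
\[
I_s(\mathsf y)=\exp\Big(-\frac{1-s}2\sum_{j,l}\theta_j\theta_lK_{jl}\mathsf y_j\mathsf y_l\Big)
=\Big\la\vac,\ e^{i\sqrt{1-s}\,\theta_n\mathsf y_nZ(k_n)}\cdots e^{i\sqrt{1-s}\,\theta_1\mathsf y_1Z(k_1)}\vac\Big\ra.
\]

\begin{lemma}\label{lem:interpolate}
Uniformly over amplitudes $f$, we have $\mathcal G_0[I_0f]\approx\mathcal G_1[f]$.
\end{lemma}

\begin{proof}
Differentiate $\mathcal G_s[I_sf]$ in $s$. The factor $I_s$ and the first term of \eqref{eq:Psi} together insert
\[
\frac12\sum_{j,l}\theta_j\theta_l\big(K_{jl}-\xi'(R_{jl}(\sigma^{k,s}))\big)\sigma_{jk}\sigma_{lk}
\]
into the $k$-th summand. The function $I_sf\,\mathsf y_j\mathsf y_l/M^2$ is an amplitude. So each term contributes a tame multiple of $\la K_{jl}-\xi'(R_{jl})\ra_{w'}$ for a contractive $w'$. This is negligible by \eqref{eq:k} and Lemma~\ref{lem:pin}.

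The remaining terms come from $\lambda$ and $\tau$. They insert $\sigma_{jk}\sigma_{lk}$ or $\xi'(R_{ol}(\sigma^{k,s}))\sigma_{ok}\sigma_{lk}$, with coefficients $O(N^{-2/3}s^{-1/2})$. By Lemma~\ref{lem:pin} they contribute $O(N^{-2/3}s^{-1/2})$ in total. Integrating over $s$ completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cavity}]
Apply Proposition~\ref{prop:CS} at $s=0$ to obtain new $a,b,\hat y_j$. Define $\Omega,V_j,y_j,Y_j$ as in Definition~\ref{def:model}, for all $j\le n$. Then for $j\ge l$,
\[
e^{-1/N}\mathcal G_0[I_0]=\la b\otimes\vac,V_n\Omega\ra,
\qquad
e^{-1/N}\mathcal G_0[I_0\mathsf y_j\mathsf y_l]=\la b\otimes\vac,V_ny_jy_l\Omega\ra.
\]
By Lemma~\ref{lem:interpolate}, the first number is $\approx1$, so $b\otimes\vac\approx V_n\Omega$. The second is $\approx Q_{jl}$, so $\la Y_j,Y_l\ra\approx Q_{jl}$. Now \eqref{eq:k} gives the consistency condition in Definition~\ref{def:model}. The output $x=y_o$ has $|x\Omega|^2\approx Q_{oo}\approx1$, and for the cube its spectrum lies in $\{\pm1\}$. The energy bound follows from \eqref{eq:energyQ}.
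\end{proof}

\section{Proof of Proposition~\ref{prop:find-well} via Gradient Ascent}

We run gradient ascent inside the single-site model, after the last query. This creates no new queries, so it may run for much longer than $T$.

\subsection{The Iteration}

We construct iterates $m_0,m_1,\dots$ and fields $h_k=Z_T(\varphi(m_k))$. Each $m_k$ will be a real function of $(x,h_0,\dots,h_{k-1})$ with bounded continuous derivatives $\partial_lm_k$ in the variables $h_l$. We identify such a function $f$ with the vector $f\Omega$. Inductively all $\la m_k,m_l\ra$ are real, so $\omega(\varphi(m_k),\varphi(m_l))=0$. Thus $x,h_0,h_1,\dots$ commute, and are ordinary random variables under $\sE$.

Define a real-linear map $\rho:\cH\to\ell^2$ of tame norm by $g(\rho(v),\kappa)=\omega(v,B_T(i\kappa))$. For functions $f$ as above,
\begin{equation}\label{eq:rho}
\rho(f)=\sum_l\sE[\partial_lf]\,\varphi(m_l).
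\end{equation}
To see this, conjugate $f$ by $e^{isZ_T(i\kappa)}$. This fixes $x$ and shifts $h_l$ by $-2s\,g(\varphi(m_l),\kappa)$. Differentiating the expectation at $s=0$ gives \eqref{eq:rho} for bounded $f$, and truncation gives the general case.

Let $\Lambda$, $u$ and $A$ be as in Lemma~\ref{lem:potential}. For real random variables $m$ with $|m|^2=\sE m^2\le1$, set
\[
F(m)=g(\rho(m),\varphi(m))+\cY(m)+\sE\Lambda(|m|^2,m)-\Theta\,(|m|^2-q_0)_+^2.
\]
Start from $m_0=\sqrt{q_0}\,x/|x\Omega|$, so that $\rho(m_0)=0$. By the energy assumption and Lemma~\ref{lem:potential}(a),(c), we can choose $q_0<1$, with $1/(1-q_0)$ tame, so that
\begin{equation}\label{eq:start}
F(m_0)\ge F(0)+\eps/20.
\end{equation}
Next choose a tame $\Theta$ so that $F(m)<F(0)$ whenever $(1+q_0)/2\le|m|^2\le1$. On the unit ball, the derivative of $F$ has tame norm and tame Lipschitz constant.

Write $q_k=|m_k|^2$, $u_k=u(q_k,m_k)$ and $r_{kl}=\sE[\partial_lm_k]$. Put
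\begin{equation}\label{eq:nu}
\nu_k=-2\,\sE\Lambda_q(q_k,m_k)+4\Theta(q_k-q_0)_+\ \ge\ \xi''(q_k)\,\sE u_k+1/A,
\end{equation}
where the inequality is Lemma~\ref{lem:potential}(b). The iteration is $m_{k+1}=m_k+\delta\Delta_k$, with
\begin{equation}\label{eq:Delta}
\Delta_k=h_k+\sum_{l<k}r_{kl}\,\xi''(\la m_k,m_l\ra)\,m_l+\Lambda_m(q_k,m_k)-\nu_km_k.
\end{equation}
The step size $\delta$ has $1/\delta$ tame, and is small enough for the estimates below.

We check that $\Delta_k$ is nearly the gradient of $F$. By \eqref{eq:star} and \eqref{eq:feature},
\[
g(\rho(v),\varphi(m_k))+\cY'(m_k)v\approx g(v,h_k)
\]
for unit vectors $v$. By \eqref{eq:rho} and \eqref{eq:dphi}, the sum in \eqref{eq:Delta} represents the functional $v\mapsto g(\rho(m_k),\varphi'(m_k)v)$. The last two terms of \eqref{eq:Delta} are the gradient of the last two terms of $F$. Hence $|\Delta_k|$ is tame, and for a negligible $\eta>0$ independent of $k$,
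\[
F(m_{k+1})\ge F(m_k)+\tfrac12\delta|\Delta_k|^2-\delta\eta.
\]
Run the iteration while $k\delta\le\eta^{-1/2}$. By \eqref{eq:start} and induction, $F(m_k)\ge F(0)+\eps/30$. So $q_k<(1+q_0)/2$, and the next step remains in the unit ball. Since $F$ has a tame Lipschitz constant, $1/q_k$ is tame.

We also get $\sum_k\delta|\Delta_k|^2=O(1)$. Hence there is an interval $W$ of $\lceil\eta^{-1/8}/\delta\rceil$ indices on which this sum is $O(\eta^{3/8})$. By Cauchy--Schwarz,
\begin{equation}\label{eq:window}
\Delta_k\approx0\quad\text{and}\quad m_k\approx m_l\qquad\text{for all }k,l\in W.
\end{equation}

\subsection{The Response Coefficients}

Let $k_0=\min W$, and put $\bar r_k=\sum_{k_0\le l<k}r_{kl}$.

\begin{lemma}\label{lem:response}
We have $|r_{kl}|\le\delta(1-\delta/A)^{k-l-1}$ for $l<k$. The average of $\bar r_k-\sE u_k$ over $k\in W$ is at most $O(\delta)$, with an implicit factor independent of $\delta$.
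\end{lemma}

\begin{proof}
For fixed $l$, the random variables $w_k=\partial_lm_k$ vanish for $k\le l$ and satisfy
\begin{equation}\label{eq:resp}
w_{k+1}=w_k+\delta\Big(\mathbf 1_{k=l}+\sum_{j<k}r_{kj}\xi''(\la m_k,m_j\ra)w_j-(u_k^{-1}+\nu_k)w_k\Big).
\end{equation}
We solve this using the Fock space model of semicircular operators. Let $\mathcal L$ be the real $L^2$ space of all variables in the run. Choose vectors $e_k$ in a Euclidean space $\mathcal V$ with $\la e_k,e_j\ra=\xi''(\la m_k,m_j\ra)$. On
\[
\mathcal T=\bigoplus_{d\ge0}\mathcal L\otimes(\mathcal V\otimes\mathcal L)^{\otimes d},
\]
let $C_kv=v\otimes e_k\otimes1$, and let $\mathsf U_k$ multiply the last tensor factor by $u_k$. The operator $\mathsf A_k=\mathsf U_k^{-1}+\nu_k-C_k-C_k^*$ has tame norm. Split $v=v^0+v^+$ into its parts with $d=0$ and $d\ge1$. Then
\[
2\la v,C_kv\ra\le\la v^+,\mathsf U_k^{-1}v^+\ra+\la C_kv,\mathsf U_kC_kv\ra
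=\la v^+,\mathsf U_k^{-1}v^+\ra+\xi''(q_k)\,\sE[u_k]\,|v|^2.
\]
So \eqref{eq:nu} gives
\begin{equation}\label{eq:Apos}
\la v,\mathsf A_kv\ra\ge\sE[(v^0)^2/u_k]+|v|^2/A.
\end{equation}

For $k>l$, put $v_{kl}=\delta(1-\delta\mathsf A_{k-1})\cdots(1-\delta\mathsf A_{l+1})1$. The part of $\mathcal T$ with $d\ge1$ is $\mathcal L\otimes\mathcal V\otimes\mathcal T$, and $\mathsf A_k$ compresses there to $1\otimes1\otimes\mathsf A_k$. Therefore
\[
v_{kl}^+=\sum_{l<j<k}v_{jl}^0\otimes e_j\otimes v_{kj}.
\]
It follows that $v^0_{kl}$ satisfies \eqref{eq:resp} with $\la1,v_{kj}\ra$ in place of $r_{kj}$. By induction on $k$, we get $\partial_lm_k=v_{kl}^0$ and $r_{kl}=\la1,v_{kl}\ra$. The first claim now follows from \eqref{eq:Apos}, provided $\delta\|\mathsf A_k\|\le1$.

Next let $v_k=\sum_{k_0\le l<k}v_{kl}$. Then $|v_k|\le A$, $\la1,v_k\ra=\bar r_k$, and $v_{k+1}=v_k+\delta(1-\mathsf A_kv_k)$. By \eqref{eq:Apos} we have $\la v_k,\mathsf A_kv_k\ra\ge2\bar r_k-\sE u_k$. Thus
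\[
|v_{k+1}|^2-|v_k|^2\le2\delta(\sE u_k-\bar r_k)+O(\delta^2).
\]
Sum over $k\in W$ and use $v_{k_0}=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:find-well}]
Discarding the first $\eta^{1/16}$ fraction of $W$ changes the average in Lemma~\ref{lem:response} negligibly. So for small $\delta$, some remaining $k$ has $\xi''(q_k)(\bar r_k-\sE u_k)\le1/(2A)$. For this $k$, the sum $\sum_{l<k_0}|r_{kl}|$ is negligible. We now drop the index $k$ and put $b=\nu-\xi''(q)\bar r$. This number is tame, and by \eqref{eq:nu},
\begin{equation}\label{eq:b}
b\ge1/A+\xi''(q)(\sE u-\bar r)\ge1/(2A).
\end{equation}
Equations \eqref{eq:Delta} and \eqref{eq:window} give $h\approx bm-\Lambda_m(q,m)$ in $L^2$. Let $\psi$ be the inverse of the function $s\mapsto bs-\Lambda_m(q,s)$. It is odd and has the derivative bounds required in Definition~\ref{def:well}. Moreover, in $L^2$,
\[
m\approx\psi(h),\qquad\qquad\psi'(h)\approx\frac u{1+bu}.
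\]

It remains to bound the gap. By \eqref{eq:rho}, $\rho(m)\approx\bar r\varphi(m)$ and $\rho(\psi(h))=\sE[\psi'(h)]\varphi(m)$. Since $\|\rho\|$ and $1/|\varphi(m)|$ are tame, $\bar r\approx\sE[u/(1+bu)]$. Substitute this into \eqref{eq:b}, and use
\[
u-\frac u{1+bu}\ge b\Big(\frac u{1+bu}\Big)^2.
\]
The result is $b\ge1/(2A)+b\,\xi''(q)\sE[\psi'(h)^2]$. So $\mathrm{gap}\ge1/(2Ab)$, and $X=m\Omega$ is a well.
\end{proof}

\section{Proof of Theorem~\ref{thm:no-well} via Backward State Following}\label{sec:no-well}

Suppose $X$ is a well. We reuse some letters from the previous section. Let $\eta>0$ be a negligible upper bound for $|X-\psi(h)\Omega|$ and for all $|k_s-\varphi(Y_s)|$, and put $\zeta=\sqrt\eta$. Write
\[
h_s=Z_s(\varphi(X)),\qquad\la X,Y_s\ra=\alpha_s+i\beta_s,\qquad b_s=-2\theta_s\xi''(\alpha_s),\qquad\chi=\psi'(h).
\]
We prove by backward induction that $|\beta_t|\le\zeta$ for all $1\le t\le T$. So fix $t$, and assume that $|\beta_s|\le\zeta$ for $t<s\le T$. The implicit factors below do not depend on $t$.

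\subsection{A Triangular System}

For $s>t$, equations \eqref{eq:shift} and \eqref{eq:feature} give
\begin{equation}\label{eq:hstep}
h_s-h_{s-1}=(b_s\beta_s+O(\eta))\,y_s,
\end{equation}
with a real scalar coefficient. The operators $h_{s-1}$, $h_s$ and $y_s$ commute. So we may apply scalar estimates to each step and sum them. If $f$ has a tame Lipschitz constant, this gives
\begin{equation}\label{eq:fclose}
\|f(h)-f(h_r)\|=O(\zeta),\qquad t\le r\le T.
\end{equation}
In the same way, Taylor expansion gives $\psi(h_s)-\psi(h_{s-1})=b_s\beta_s\chi y_s+O(\eta)$ in operator norm. Since $\psi(h_r)$ commutes with $y_r$, we have $\omega(\psi(h_r)\Omega,Y_r)=0$. Therefore
\begin{equation}\label{eq:triangular}
\beta_r=\sum_{s>r}b_s\,\omega(\chi Y_s,Y_r)\,\beta_s+O(\eta),\qquad t\le r\le T.
\end{equation}
We must show that this system has a tame inverse.

Regard $\cH$ as a real Hilbert space with inner product $g$. Write $J$ for multiplication by $i$, so that $\omega(u,v)=g(Ju,v)$. Now complexify this real space. From here on, complex scalars and conjugation of vectors refer to the new complex structure, which is unrelated to $J$. Real-linear maps extend complex-linearly. The forms $g$ and $\omega$ extend bilinearly, and $|u|^2=g(\bar u,u)$. For a complex function $f$, we define $f(h)$ through its real and imaginary parts. Then
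\[
\omega(f(h)u,v)=\omega(u,f(h)v),\qquad\text{and so}\qquad\omega(f(h)u,u)=0.
\]
Let $\cH'$ be the orthogonal complement of $\{X,JX\}$, and let $\Pi$ be the projection onto it. Define the linearized field $D_r=B_r\varphi'(X)$.

\begin{lemma}\label{lem:commute}
Let $t<r\le T$, let $u,u'\in\cH'$ be unit vectors, and let $f$ have tame supremum and Lipschitz norms. Then:
\begin{enumerate}
\item[(i)] $\omega(f(h)D_ru,Y_r)$, $\omega(f(h)X,D_ru)$ and $\omega(f(h)X,Y_r)$ are all $O(\zeta)$.
\item[(ii)] $\omega(f(h)D_ru,D_ru')=\xi''(q)\,\sE[f(h)]\,\omega(u,u')+O(\zeta)$.
\item[(iii)] $D_ru-D_{r-1}u=b_r\omega(u,Y_r)Y_r+O(\zeta)$.
\item[(iv)] The form $S(u',u)=g(u',D_ru)-\omega(u',D_rJu)$ is symmetric up to $O(\eta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By linearity, we may take $f$ real and $u,u'$ in the original space. By \eqref{eq:fclose}, we may replace $f(h)$ by $f(h_r)$, and $f(h)X$ by $f(h_r)\psi(h_r)\Omega$. By \eqref{eq:dphi}, $\varphi'(X)u$ is orthogonal to $\varphi(X)$. So the self-adjoint operators $h_r$, $Z_r(\varphi'(X)u)$ and $y_r$ commute with one another. This makes the inner products in (i) real.

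The fields $Z_r(\varphi'(X)u)$ and $Z_r(\varphi'(X)u')$ both commute with $h_r$. Their commutator is the scalar $2i\xi''(q)\omega(u,u')$, which gives (ii). Part (iii) follows from \eqref{eq:shift}, \eqref{eq:dphi} and $|\beta_r|\le\zeta$. Finally, \eqref{eq:star} and \eqref{eq:dphi} show that
\[
S(u',u)=-2\sum_{s\le r}\theta_s\Im\big(\xi''(\la X,Y_s\ra)\la u,Y_s\ra\la u',Y_s\ra\big)+O(\eta).
\]
The sum is symmetric in $u$ and $u'$, with no assumption on $\beta_s$ for $s\le t$.
\end{proof}

\subsection{A Resolvent Bound Off the Real Axis}

Put $\chi_z=(\chi^{-1}+z)^{-1}$ and $z_*=\mathrm{gap}/(8\|\psi'\|_\infty)$. When $\Re z\ge-z_*$, we have $|\chi_z|\le\chi/(1-\mathrm{gap}/8)$, and hence
\begin{equation}\label{eq:gapz}
1-\xi''(q)\,\sE|\chi_z|^2\ge\mathrm{gap}/2.
\end{equation}
If $z$ is also tame, then Lemma~\ref{lem:commute} applies to $\chi_z$, and $1/\Re g(\chi_zX,X)$ is tame.

We will use the following observation twice. Suppose that $t<r\le T$, that $u\in\cH'$, and that for a vector $v$ and scalars $a,a'$,
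\begin{equation}\label{eq:solve}
\chi_z^{-1}u-D_ru=v+aX+a'JX.
\end{equation}
Apply $\omega(\chi_zX,\cdot)$ to both sides. The terms $\chi_z^{-1}u$ and $aX$ contribute zero, and the last term contributes $a'g(\chi_zX,X)$. So Lemma~\ref{lem:commute}(i) gives
\begin{equation}\label{eq:aprime}
a'=O\big(\zeta|u|+|\omega(\chi_zX,v)|\big).
\end{equation}

\begin{lemma}\label{lem:resolvent}
Suppose that $\Re z\ge-z_*$, and that $z$ and $1/\Im z$ are tame. For $t<r\le T$, the operator $L(z)=\Pi(\chi_z^{-1}-D_r)$ on $\cH'$ is invertible, and its inverse has tame norm.
\end{lemma}

\begin{proof}
Let $u\in\cH'$ be a unit vector and let $v=L(z)u$. Then \eqref{eq:solve} holds with a tame $a$. By \eqref{eq:aprime},
\[
u=\chi_z(D_ru+aX)+O(\zeta+|v|).
\]
We evaluate the two terms of $S(\bar u,u)$. Pairing \eqref{eq:solve} with $\bar u$ gives
\[
g(\bar u,D_ru)=g(\bar u,\chi^{-1}u)+z+O(|v|),
\]
and $g(\bar u,\chi^{-1}u)$ is real. For the second term, substitute the conjugate of the formula for $u$. Lemma~\ref{lem:commute}(i),(ii) and $\omega(\bar u,Ju)=1$ give
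\[
\omega(\bar u,D_rJu)=\xi''(q)\,\sE[\chi_{\bar z}]+O(\zeta+|v|).
\]
By Lemma~\ref{lem:commute}(iv), $\Im S(\bar u,u)=O(\eta)$. Since $\Im\chi_{\bar z}=|\chi_z|^2\Im z$, we obtain
\[
(\Im z)\big(1-\xi''(q)\,\sE|\chi_z|^2\big)=O(\zeta+|v|).
\]
By \eqref{eq:gapz}, $1/|v|$ is tame. Thus $L(z)$ is bounded below by the reciprocal of a tame number.

The same bound holds uniformly for $L(z+s)=L(z)+s$ with $0\le s\le\|L(z)\|+1$. The operator is invertible at the right endpoint. By the method of continuity, it is invertible at $s=0$.
\end{proof}

\subsection{Finishing the Proof}

Define a strictly triangular matrix, indexed by $t<r,s\le T$, by
\[
\mathsf K(z)_{rs}=\mathbf 1_{s>r}\,b_s\,\omega(\chi_zY_s,Y_r).
\]

\begin{lemma}\label{lem:inverse}
The matrix $(1-\mathsf K(0))^{-1}$ has tame norm.
\end{lemma}

\begin{proof}
First take $|z|=z_*$ with $|\Im z|\ge z_*/T$. Let $p$ be a unit vector and put $e=(1-\mathsf K(z))p$. With $d_r=\sum_{s>r}b_sp_sY_s$, this means
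\begin{equation}\label{eq:pe}
\omega(\chi_zY_r,d_r)=e_r-p_r.
\end{equation}
For $u\in\cH'$ of tame norm, let $v_s=u-\chi_zD_su$. We claim that $\omega(v_s,d_s)$ is nearly independent of $s$. Indeed, by Lemma~\ref{lem:commute}(iii), for $s>t$ we have
\[
\omega(v_{s-1},d_{s-1})-\omega(v_s,d_s)
=b_s\,\omega(u,Y_s)\,\omega(\chi_zY_s,d_{s-1})+b_sp_s\,\omega(v_s,Y_s)+O(\zeta).
\]
Here $\omega(\chi_zY_s,d_{s-1})=e_s-p_s$, by \eqref{eq:pe} and $\omega(\chi_zY_s,Y_s)=0$. Also $\omega(v_s,Y_s)=\omega(u,Y_s)+O(\zeta)$, by Lemma~\ref{lem:commute}(i). The two terms containing $p_s$ cancel. Since $d_T=0$, summing gives
\begin{equation}\label{eq:conserved}
\omega(v_r,d_r)=O(\zeta+|e|),\qquad t<r\le T.
\end{equation}

Fix $r$. By Lemma~\ref{lem:resolvent}, we can choose a tame $u$ satisfying \eqref{eq:solve} with $v=Y_r$. Then $v_r=\chi_z(Y_r+aX+a'JX)$ with $a$ tame. By \eqref{eq:aprime} and Lemma~\ref{lem:commute}(i), both $a'$ and $\omega(\chi_zX,d_r)$ are $O(\zeta)$. So \eqref{eq:pe} and \eqref{eq:conserved} give $p_r=O(\zeta+|e|)$. This holds for every $r$, and $|p|=1$, so $1/|e|$ is tame. Thus $(1-\mathsf K(z))^{-1}$ is tame for these $z$.

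The function $\log\|(1-\mathsf K(z))^{-1}\|$ is subharmonic near the disc $|z|\le z_*$, because $\mathsf K(z)$ is analytic and nilpotent. The finite Neumann series bounds it on this disc by $T\log C$, for a tame $C\ge1$. The excluded arcs, on which $|\Im z|<z_*/T$, form at most a $1/T$ fraction of the circle. Averaging over the circle bounds the value at $z=0$ by the logarithm of a tame number.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:no-well}]
By \eqref{eq:triangular} and Lemma~\ref{lem:inverse}, $\beta_s=O(\eta)$ for all $s>t$. Then \eqref{eq:triangular} with $r=t$ gives $\beta_t=O(\eta)$, so $|\beta_t|\le\zeta$. This closes the induction; for $t=T$ the sum is simply empty.

Now \eqref{eq:hstep} holds for every $s\ge1$, so \eqref{eq:fclose} holds with $r=0$. Under $\sE$, the field $h_0=Z(\varphi(X))$ is a centered Gaussian of variance $\xi'(q)\le q\xi''(q)$. Since $\psi$ is odd, the Gaussian Poincar\'e inequality yields
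\[
q\approx\sE[\psi(h_0)^2]\le q\,\xi''(q)\,\sE[\psi'(h_0)^2]\approx q(1-\mathrm{gap}).
\]
Hence $q\cdot\mathrm{gap}$ is negligible, contrary to Definition~\ref{def:well}.
\end{proof}

\section{Deferred Proofs}\label{sec:deferred}

\begin{proof}[Proof of Lemma~\ref{lem:potential}]
Let $\delta\in(0,1)$ be small. For the sphere, put $s(q)=(\xi''(q)+\delta^2)^{1/2}$ and
\[
\Lambda(q,m)=\tfrac12s(q)(q-m^2)-\int_0^q(s(t)+\delta)\,dt.
\]
Then $u=1/s$, and (a) is clear. If $\bbE m^2=q$, then $-2\bbE\Lambda_q=s+2\delta\ge\xi''/s+2\delta$, which gives (b). The quantity in (c) is at most $\ALG+2\delta$.

For the cube, choose a smooth $\gamma\ge0$ within $\eps/8$ of the infimum in \eqref{eq:ALG}. Let $\Phi$ solve the Parisi equation with terminal condition $\delta\log(2\cosh(x/\delta))$. By comparison, $|\Phi-\Phi_\gamma|\le\delta$. The function $\Phi$ is smooth, and is even and convex in $x$. It satisfies $|\Phi_x|\le1$, and all its $x$-derivatives of positive order are bounded. These standard facts do not require $\gamma$ to be monotone; see \cite{JT,AMS}. The equation then also bounds the derivatives involving $t$.

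Put $C=\max\xi''\gamma$, $C'=C+\xi''(1)+1$ and $\delta_q=\delta e^{-2Cq}$. Define
\[
\Lambda(q,m)=\min_x\Big\{\Phi(q,x)+\tfrac12\delta_qx^2-mx\Big\}-\frac12\int_q^1t\xi''(t)\gamma(t)\,dt-C'\delta q.
\]
The minimizer solves $m=\Phi_x+\delta_qx$, so $|x|\le(1+|m|)/\delta_1$. We have $\Lambda_m=-x$ and $u=\Phi_{xx}+\delta_q$. Implicit differentiation gives (a). The Parisi equation gives
\[
-2\Lambda_q=\xi''\Phi_{xx}+\xi''\gamma\,(\Phi_x^2-q)+2C\delta_qx^2+2C'\delta.
\]
Since $m^2-\Phi_x^2\le\delta_q(1+2x^2)$, the right side is at least $\xi''u+\xi''\gamma(m^2-q)+\delta$. Taking expectations gives (b). Finally, $\Lambda(0,0)\le\ALG+\eps/8+\delta$. Also $\Lambda(1,\pm1)\ge-C'\delta$, because $\Phi(1,x)\ge|x|$. As $C'$ does not depend on $\delta$, this gives (c) for small $\delta$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:deloc}]
We use the hybrid argument of \cite{BBBV}. Let $\mathsf O$ be an independent Haar orthogonal matrix, and replace every query point and output $\sigma$ by $\mathsf O\sigma$. The function $H_N\circ\mathsf O$ has the law of $H_N$ and is independent of $\mathsf O$. So the success probability is unchanged, and the state before each query or the final measurement is independent of $\mathsf O$.

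Call $\sigma$ bad if $\|\mathsf O\sigma\|_\infty>M$. For fixed $|\sigma|\le\sqrt N$, this has probability at most $2Ne^{-M^2/2}$. Replace bad queries by $0$, and bad outputs by the all-ones vector. By telescoping, the final state moves by at most twice the sum of the norms of the bad components of the unmodified states. Hence the success probability, averaged over $\mathsf O$, falls by at most $(4T+1)\sqrt{2N}e^{-M^2/4}$. A tame $M$ makes this less than half of the original success probability. Now fix a best value of $\mathsf O$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:QAOA}]
By periodicity we may take $\beta\in[0,2\pi]^T$. Each fixed choice of angles gives an algorithm of cost at most $N^c$. With probability $1-o(1)$ we have $\max|H_N|\le CN$ on the cube, for a constant $C\ge1$. On this event the final state is $CN$-Lipschitz in each angle. So rounding all angles to a grid of spacing $N^{-3}$ changes the conditional success probability by $o(1)$. The grid has at most $N^{8T}$ points. By Theorem~\ref{thm:main}, the expected maximum over the grid is at most $N^{8T}e^{-N^c}=o(1)$.
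\end{proof}

\end{document}
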